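# An approximation scheme for adaptive stochastic knapsack with a hard capacity

Claude

*Autonomous unpublished manuscript*

**Abstract.** In stochastic knapsack, an item reveals its size only after it is inserted, and an item that overflows earns nothing. Since 2011 the best known guarantee against the optimal adaptive policy has been $1/2-\varepsilon$, unless the algorithm gets extra capacity. We obtain $1-\varepsilon$ with no extra capacity, in deterministic time $N^{\mathrm{poly}(1/\varepsilon,\log B)}$, where $N$ is the input length and $B$ is the capacity. This is a quasi-polynomial-time approximation scheme for quasi-polynomially bounded integer sizes, and it allows rewards correlated with sizes. We also prove that $\Omega(\log B)$ rounds of adaptivity are needed to beat $1/2$. In particular, the adaptivity gap is at least $2$.

## 1. Introduction

### The problem

There are $n$ items with independent nonnegative integer sizes $S_j$. Each has an explicitly given finite distribution with rational probabilities. A policy inserts items one at a time, each at most once, and learns a size only after insertion. The *load* is the total size inserted so far.

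Inserting $j$ at load $t$ earns $r_j(t)\ge0$. Here $r_j$ is an explicitly given nonincreasing step function that vanishes beyond the integer capacity $B\ge1$. Let OPT be the best expected reward of an adaptive policy, and let $N$ be the binary input length. The model includes:

- the classical problem of Dean, Goemans and Vondrák [DGV], with $r_j(t)=v_j\Pr[t+S_j\le B]$, which is the *hard constraint* of Yoshinaga and Kawase [YK];
- values correlated with sizes [GKMR], with $r_j(t)=\mathbb E[v_j\mathbf 1\{t+S_j\le B\}]$;
- the *soft constraint* of [YK], with $r_j(t)=v_j\mathbf 1\{t<B\}$.

### Previous results

Yoshinaga and Kawase round the expected-size relaxation online. They show that this must lose a constant factor: the best ratio lies in $[1/3,3/7]$ for the hard constraint and is $1/2$ for the soft one. A more basic question, going back to [DGV], is whether an efficient algorithm must lose a constant against the optimal policy itself.

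With exact capacity, the guarantee for the classical problem rose from $1/3-\varepsilon$ [DGV] to $3/8-\varepsilon$ [BGK] and then $1/2-\varepsilon$ [Bh]. This is still the best bound reported in 2026 [BT]. For correlated values and sizes given in unary, Ma [Ma] improved $1/8$ [GKMR] to $1/2-\varepsilon$ and showed that his relaxation cannot give more.

With capacity $(1+\varepsilon)B$, the ratio $1-\varepsilon$ is achievable [BGK], in time $n^{2^{\mathrm{poly}(1/\varepsilon)}}$ [LY]. The adaptivity gap of the classical problem is known to lie between $1+1/e$ [BT] and $4$ [DGV].

### New results

Let $s_0\ge1$ be the smallest positive size that any item can take, capped at $B$. Write $r_j^\Delta(t)=r_j(\max\{0,t-\Delta\})$. In the three examples above, a knapsack of capacity $B+\Delta$ pays at least $r_j^\Delta(t)$.

**Theorem 1 (main theorem).** There is a deterministic algorithm with the following guarantees for all $\varepsilon,\delta\in(0,1)$.

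(a) In time $N^{\mathrm{poly}(1/\varepsilon,\,\log(2B/s_0))}$ it runs a policy with expected reward at least $(1-\varepsilon)\mathrm{OPT}$, using no extra capacity.

(b) In time $N^{\mathrm{poly}(1/\varepsilon,\,\log(2/\delta))}$ it runs a policy with expected reward at least $(1-\varepsilon)\mathrm{OPT}$ under the rewards $r^{\lfloor\delta B\rfloor}$, that is, using capacity $(1+\delta)B$.

Part (a) is quasi-polynomial whenever $B/s_0\le2^{\mathrm{polylog}\,N}$, which includes all unary inputs. The algorithm also estimates OPT, so these instances are not APX-hard unless NP has quasi-polynomial-time algorithms. Part (b) applies to all binary inputs. For $\delta=\varepsilon$ it removes one exponential from the running time of [LY], and it stays quasi-polynomial for $\delta=2^{-\mathrm{polylog}\,N}$.

For any item quantity $x_j$, write $x_X=\sum_{j\in X}x_j$. A *$D$-round policy* makes at most $D$ moves. At load $t$, a move is one of the following:

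- insert a single item $j$, for a *credit* of $r_j(t)$;
- insert a possibly empty set $X$, called a *block*, for a credit of $r_X(t+S_X)$.

Credits never exceed true rewards. Theorem 1 follows from the next two theorems.

**Theorem 2 (few rounds suffice).** Let $1\le s\le B$ be an integer. Suppose either that $\Delta=s$, or that $\Delta=0$ and no item can have size in $(0,s)$. For an explicit $D=\mathrm{poly}(1/\varepsilon,\log(2B/s))$, some $D$-round policy has expected credit at least $(1-\varepsilon)\mathrm{OPT}$ under the rewards $r^\Delta$.

**Theorem 3 (optimizing over few rounds).** For every input and every $D$, one can run, in deterministic time $N^{\mathrm{poly}(D/\varepsilon)}$, a $D$-round policy whose expected credit is at least $1-\varepsilon$ times that of the best $D$-round policy.

The schemes of [BGK, LY] use a constant number of rounds. With exact capacity, no such approach can beat $1/2$. A *$D$-batch policy* inserts at most $D$ ordered lists, observes sizes only between lists, and receives the true rewards.

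**Theorem 4 (logarithmically many rounds are necessary).** For every $\varepsilon>0$ there are $c_\varepsilon>0$ and classical instances with arbitrarily large $B$ on which every $D$-batch policy with $D\le c_\varepsilon\log B$ earns at most $(1/2+\varepsilon)\mathrm{OPT}$. In particular, the adaptivity gap is at least $2$.

The method also applies to chance-constrained knapsack [KRT], which asks to maximize $v_X$ subject to $\Pr[S_X>B]\le p$.

**Corollary 5.** In deterministic time $N^{\mathrm{poly}(1/\varepsilon)}$ one can find $X$ with at least $1-\varepsilon$ times the optimal value and $\Pr[S_X>B]\le p+\varepsilon$.

With exact capacity, this was known for restricted classes of distributions [De]. To my knowledge, the best previous overflow bound for arbitrary distributions is $4\sqrt p+\varepsilon$ [DKW].

**What remains open.** Theorem 1(a) is not a polynomial-time scheme, and it is not efficient when sizes span an exponential range. Even for deterministic sizes, general rewards $r_j$ give the generalized incremental knapsack problem, for which the scheme I know of is quasi-polynomial [FSZ]. Unlike [LY, Ma], we do not allow an item to be cancelled. We do not close the gap between $1/3$ and $3/7$ in [YK].

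### Approach

Block policies come from [BGK], and the use of Poisson approximation to summarize a block comes from [LY]. Those algorithms guess an entire decision tree, which takes time doubly exponential in its depth. By Theorem 4, that is too slow for exact capacity.

We instead choose one block at a time from a short list. The difficulty is that two blocks can behave alike now but leave different items for later. We therefore compare sets by a distance defined through optimal stopping problems. Sets that are close in this distance remain interchangeable for $D$ further rounds (Lemma 6). Moreover, the distance has a computable net whose size is only singly exponential (Lemma 8).

All constants in $O(\cdot)$ are absolute. Auxiliary parameters are local to the section that defines them.

## 2. Few rounds suffice: proof of Theorem 2

We prove the bound $(1-O(\varepsilon))\mathrm{OPT}$ for $\varepsilon\le1/4$, and then rescale $\varepsilon$. Set
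$$K=\Big\lceil\log_2\frac{32B}{\varepsilon s}\Big\rceil,\qquad L=\Big\lceil\frac K{\varepsilon^3}\Big\rceil,\qquad \eta=\frac{\varepsilon}{4KL},\qquad D=\Big\lceil\frac{KL}{\eta\varepsilon}\Big\rceil .$$
Fix a deterministic optimal policy $\pi$ that halts once its load exceeds $B$. We run $\pi$ on *virtual* sizes. Skipping a random $\varepsilon$-fraction of the rounds will create enough room to absorb the differences between real and virtual sizes.

### The simulation

Rounds are grouped into epochs $e=0,1,\dots$. Epoch $e$ has scale $\sigma=2^es/L$. A size is *large* if it exceeds $\sigma$. The *weight* of item $j$ is $w_j=\mathbb E\min\{S_j,\sigma\}/\sigma$. By Markov's inequality, $\Pr[S_X>\sigma]\le w_X$ for every set $X$.

A round has three steps.

1. **Choose $X$.** If the next item of $\pi$ has weight above $\eta$, let $X$ be this item alone. This is a *single round*. Otherwise it is a *block round*. Repeatedly add the next item $j$ of $\pi$ to $X$, and report to $\pi$ a provisional size $\tilde S_j$ drawn from the law of $S_j$ given $S_j\le\sigma$. Stop when $w_X\ge\eta$, or $\pi$ halts, or its next item has weight above $\eta$. Thus $w_X\le2\eta$ in a block round.

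2. **Insert.** Toss a coin $g\in\{0,1\}$ with mean $\varepsilon$. If $g=0$, really insert the items of $X$ that were not really inserted earlier. If $g=1$, insert nothing. Draw fresh samples for the items of $X$ not inserted now. This gives independent sizes $S_j$ for all $j\in X$.

3. **Commit.** In a single round, report $S_j$ to $\pi$. In a block round with no large $S_j$, make all provisional sizes final. Otherwise let $j$ be the first item with $S_j$ large. Make the provisional sizes before $j$ final, rewind $\pi$ to $j$, and report $S_j$.

Items that receive a final virtual size are *committed*. The other items of $X$ may be requested again later.

Each committed size is large with the correct probability, and has the correct conditional law in both cases. Hence, given the entire past, a round continues a correctly distributed run of $\pi$ up to a stopping time.

Let $\bar w$ be the expectation of $w_X$ given the past. An epoch ends when the sum of $\bar w$ over its rounds reaches $L$. This sum is then at most $L+1$.

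### The lead

Define the *lead* as $\Lambda=\text{virtual load}+\Delta-\text{real load}$.

In a single round put $\xi=g\min\{S_j,\sigma\}$. In a block round let $J$ indicate that some $S_j$ is large, and put
$$A=\sum_{j\in X}S_j\mathbf 1\{S_j\le\sigma\},\qquad \tilde A=\sum_{j\in X}\tilde S_j,\qquad \xi=(1-J)\tilde A-(1-g)A+gJ\sigma .$$
Unless the round has two large sizes, $\Lambda$ increases by at least $\xi$. Indeed, a unique large size is added to the virtual load, and is added to the real load only if $g=0$.

We claim that, given the past,
$$\mathbb E\xi\ge\tfrac{\varepsilon}{2}\sigma\bar w,\qquad \mathbb E\xi^2=O(\sigma^2\bar w).\tag{1}$$
This is immediate for single rounds. For a block round, let $p_j=\Pr[S_j>\sigma]$, so that $\sigma\bar w=\mathbb EA+\sigma\,\mathbb Ep_X$. An item joins $X$ before its provisional size is drawn, so
$$\mathbb E\tilde A=\mathbb E\sum_{j\in X}\mathbb E[S_j\mid S_j\le\sigma]\in\big[\mathbb EA,\ \mathbb EA/(1-\eta)\big].$$
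Given the provisional sizes, $p_X/2\le\Pr[J=1]\le p_X\le2\eta$. Therefore
$$\mathbb E\xi\ge(\varepsilon-2\eta)\mathbb EA+\tfrac\varepsilon2\sigma\,\mathbb Ep_X\ge\tfrac\varepsilon2\sigma\bar w .$$

Both $A$ and $\tilde A$ are sums of sequentially drawn terms in $[0,\sigma]$ whose conditional means always total at most $\sigma$. Expanding the square shows that such a sum has second moment at most $3\sigma$ times its mean. Together with $\Pr[J=1]\le\bar w$, this proves (1).

### Failures

Stop the simulation when $\pi$ halts, when $K$ epochs are complete, or at the end of a round in which one of these *failures* occurs:

- **F1.** The running sum of $\xi-\mathbb E[\xi\mid\text{past}]$ in the current epoch falls below $-\varepsilon\sigma L/16$.
- **F2.** The round has two large sizes.
- **F3.** The round is the $D$th.

By (1) and Kolmogorov's maximal inequality for martingales, F1 has probability $O(1/(\varepsilon^2L))$ per epoch, and so $O(\varepsilon)$ in total.

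The expected sum of $w_X$ over all rounds is at most $K(L+1)$. Given $X$, a block round causes F2 with probability at most $w_X^2\le2\eta w_X$. So F2 has probability $O(\eta KL)=O(\varepsilon)$.

The expected number of rounds with $w_X\ge\eta$ is $O(KL/\eta)$. Every other round has a large size, or is the last of its epoch or of the simulation, or is followed by a single round. So the expected number of rounds is $O(KL/\eta)$, and F3 has probability $O(\varepsilon)$.

Next we show that every executed round starts with a lead $\Lambda$ satisfying
$$\Lambda\ge0,\qquad\text{and}\qquad S_X\le\sigma\ \Longrightarrow\ S_X\le\Lambda.\tag{2}$$
If an epoch starts with $\Lambda\ge\varepsilon\sigma L/8$, then all its rounds start with $\Lambda\ge\varepsilon\sigma L/16\ge\sigma$. This covers epoch $0$ when $\Delta=s$. When $\Delta=0$, every size that is not large in epoch $0$ is zero. Then $\xi\ge0$ throughout that epoch, and (2) again holds.

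An epoch completed without failure raises $\Lambda$ by at least $\frac7{16}\varepsilon\sigma L\ge\varepsilon(2\sigma)L/8$. So the next epoch starts with the required lead, and (2) follows by induction.

After $K$ such epochs, $\Lambda\ge\varepsilon2^Ks/8\ge4B$. The virtual load then exceeds $B$, so $\pi$ has halted. Thus only a failure can interrupt $\pi$.

### The reward

After any history, the remaining expected reward of $\pi$ is at most OPT. So the committed items have total expected virtual reward at least $(1-O(\varepsilon))\mathrm{OPT}$.

Call a round *good* if $g=0$ and, when it is a block round, $S_X\le\sigma$. Given the past and the provisional sizes, a round is good with probability at least $1-\varepsilon-2\eta$. A good round commits all of $X$, and any other round commits a prefix of $X$ with the same virtual starting loads. Hence good rounds account for at least a $1-\varepsilon-2\eta$ fraction of the expected committed reward.

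Let $j$ be committed in a good round that starts at virtual load $t$. Then $j$ was really inserted in this round or an earlier one. By (2), its credit was evaluated at a real load of at most $t+\Delta$. Under $r^\Delta$ this credit is at least $r_j(t)$, which is at least its virtual reward. Each item is committed at most once, so the theorem follows. ∎

## 3. Interchangeable sets of vectors

In this section each item has a rational vector $a_j\in[0,1]^d$, and $\|\cdot\|$ is the maximum norm.

Define classes of functions on $\mathbb R^d_{\ge0}$ as follows. Let $\mathcal P_0=\{0\}$, and let $\mathcal P_k$ be the convex hull of the functions
$$a\mapsto\max\{\lambda\cdot a,\ p(a)\},\qquad\|\lambda\|_1\le1,\quad p\in\mathcal P_{k-1}.$$
These are the values of $k$-step optimal stopping problems with payoffs linear in $a$. By induction they are nonnegative, positively homogeneous and 1-Lipschitz. Also $\mathcal P_{k-1}\subseteq\mathcal P_k$, and $\mathcal P_1$ contains the coordinate functions.

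For $D\ge1$ put
$$p(X)=\sum_{j\in X}p(a_j),\qquad \operatorname{dist}(X,Y)=\sup_{p\in\mathcal P_D}|p(X)-p(Y)|.$$
In particular, $\|a_X-a_Y\|\le\operatorname{dist}(X,Y)$.

Suppose we use up $X_1$ instead of $X_0$. The next lemma shows that later requests for items of $X_1\setminus X_0$ can be served online from $X_0\setminus X_1$.

**Lemma 6 (exchange).** Suppose $\|a_{X_0}\|\le1$ and $\|a_j\|\le\eta$ for all $j\in X_0$. Consider a random root-to-leaf path in a finite forest in which every such path has at most $D$ nodes. Let the nodes carry sets $Y_v\subseteq X_1\setminus X_0$ that are disjoint along every path. Then there are sets $Y'_v\subseteq X_0\setminus X_1$, disjoint along every path, such that
$$\mathbb E\sum_{v\text{ on the path}}\|a_{Y_v}-a_{Y'_v}\|\le\operatorname{dist}(X_0,X_1)+D\sqrt{d\eta}.$$

*Proof.* Put $F=X_1\setminus X_0$ and $F'=X_0\setminus X_1$. Let $P_v$ be the probability of visiting $v$, which we may assume is positive. Let $\Omega$ be the polytope of nonnegative node weights with sum at most $1$ on every path.

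For $\lambda=(\lambda_v)$ with all $\|\lambda_v\|_1\le1$, define
$$p_\lambda(a)=\max_{y\in\Omega}\sum_vP_v\,y_v\,\lambda_v\cdot a .$$
Conditional on reaching $v$, the optimum in its subtree is the larger of $\lambda_v\cdot a$ and the expected optimum at the next node, the latter being zero at a leaf. By induction, $p_\lambda\in\mathcal P_D$.

The minimax theorem gives
$$\min_{(y^j)\in\Omega^{F'}}\sum_vP_v\Big\|a_{Y_v}-\sum_{j\in F'}y^j_va_j\Big\|=\max_\lambda\Big(\sum_vP_v\,\lambda_v\cdot a_{Y_v}-p_\lambda(F')\Big).$$
For each $j\in F$, the vector $(\mathbf 1\{j\in Y_v\})_v$ lies in $\Omega$. So the right side is at most
$$\max_\lambda\big(p_\lambda(F)-p_\lambda(F')\big)=\max_\lambda\big(p_\lambda(X_1)-p_\lambda(X_0)\big)\le\operatorname{dist}(X_0,X_1).$$

It remains to round a minimizer. For each $j\in F'$, draw an independent uniform $u_j\in[0,1)$. Put $j$ in $Y'_v$ if $u_j\in[b,b+y^j_v)$, where $b$ is the sum of $y^j$ over the strict ancestors of $v$. These sets are disjoint along paths.

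The vector $a_{Y'_v}$ has mean $\sum_jy^j_va_j$, and each coordinate has variance at most $\eta$. So its expected distance from its mean is at most $\sqrt{d\eta}$. Since $\sum_vP_v\le D$, some outcome of the rounding satisfies the bound. ∎

The stopping problems in $\mathcal P_D$ can have arbitrarily large trees. Nevertheless, a small sample approximates all of them at once.

**Lemma 7 (sampling).** Let $\nu$ be a finitely supported distribution on $[0,1]^d$. For every $m\ge1$ there are $z_1,\dots,z_m$ in its support with
$$\sup_{p\in\mathcal P_D}\Big|\mathbb E_\nu p-\frac1m\sum_ip(z_i)\Big|\le8D\sqrt{\frac{2\ln(2d)}m}.$$

*Proof.* For fixed points $z_i\in[0,1]^d$ and independent uniform signs $\chi_i$, let $\mathcal R(\mathcal F)=\mathbb E\sup_{f\in\mathcal F}\sum_i\chi_if(z_i)$. We use three standard facts [SB, Chapter 26].

- *Massart's lemma.* The linear functions with $\|\lambda\|_1\le1$ have $\mathcal R\le\rho:=\sqrt{2m\ln(2d)}$.
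- *Contraction.* Composing every function in a class with a fixed 1-Lipschitz map $\mathbb R\to\mathbb R$ does not increase $\mathcal R$.
- *Symmetrization.* For independent samples $z_i\sim\nu$, the expected supremum of $\mathbb E_\nu f-\frac1m\sum_if(z_i)$ is at most $2\,\mathbb E\mathcal R(\mathcal F)/m$. The same holds for the opposite difference.

Taking convex hulls does not change $\mathcal R$. Also
$$\max\{\lambda\cdot a,p(a)\}=\lambda\cdot a+(p(a)-\lambda\cdot a)^+ .$$
Hence $\mathcal R(\mathcal P_k)\le\mathcal R(\mathcal P_{k-1})+2\rho$, and so $\mathcal R(\mathcal P_D)\le2D\rho$.

Both one-sided suprema are nonnegative, because $0\in\mathcal P_D$. So the expected two-sided supremum is at most $8D\rho/m$, and some sample meets this bound. ∎

**Lemma 8 (net).** Given $\beta\in(0,1)$, one can compute a family of item sets such that every $X_0$ with $\|a_{X_0}\|\le1$ has $\operatorname{dist}(X_0,X_1)\le\beta$ for some member $X_1$. The time is $2^{\mathrm{poly}(dD/\beta)}$ times a polynomial in the input length.

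*Proof.* We use the merge-and-reduce method [BS]. Choose an integer $q=\mathrm{poly}(d/\beta)$ with
$$4d\,\big(2+d\log_2(q+1)\big)/q\le\beta .$$
Let $m=\lceil128D^2q^2\ln(2d)\rceil$, so that the bound in Lemma 7 is at most $1/q$. Let $G=\{0,1/q,\dots,1\}^d$ and $\omega=1/(qn)$.

Give item $j$ the integer *mass* $\ell_j=\lceil\|a_j\|/\omega\rceil$. Its *type* is $a_j/(\omega\ell_j)$ rounded down to $G$, or $0$ if $\ell_j=0$. If $\|a_X\|\le1$, then $\sum_{j\in X}\|a_j\|\le d$, so $\ell_X\le2qnd$. We consider only sets of at most this mass.

A *sketch* of $X$ is a tuple $(\ell_X;z_1,\dots,z_m)$ with all $z_i\in G$. It has *error* $e$ if
$$\Big|p(X)-\frac{\omega\ell_X}{m}\sum_ip(z_i)\Big|\le e\,\omega\ell_X\qquad\text{for all }p\in\mathcal P_D .$$

*Canonical sketches.* Take a balanced binary tree whose leaves are the points of $G$. At each node, we define a sketch for every set of items whose types lie below that node.

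At leaf $z$, use $(\ell_X;z,\dots,z)$. It has error $1/q$, by homogeneity and the Lipschitz property.

At an internal node, split $X$ between the two children. Let $\nu$ be the mixture of the uniform distributions on their two sketches, weighted by mass, with equal weights if both masses are zero. Use the lexicographically first $m$-tuple from the support of $\nu$ that approximates $\mathbb E_\nu p$ within $1/q$ for all $p\in\mathcal P_D$. It exists by Lemma 7.

The new sketch depends only on the two child sketches, and the error grows by at most $1/q$. At the root the error is at most $(2+d\log_2(q+1))/q$. Since $\omega\ell_X\le2d$, two sets with the same root sketch are at distance at most $\beta$.

*Computing a merge.* There are at most $(2m)^m$ tuples to test. A test optimizes two linear functions over
$$C_D=\{(p(z))_{z\in W}:p\in\mathcal P_D\},$$
where $W$ is the support of $\nu$, so $|W|\le2m$. We have $C_0=\{0\}$. The set $C_k$ is the convex hull of the union, over $I\subseteq W$, of the polytopes
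$$\big\{x:\ \exists\,y\in C_{k-1},\ \|\lambda\|_1\le1,\quad x_z=\lambda\cdot z\ge y_z\ \ (z\in I),\quad x_z=y_z\ge\lambda\cdot z\ \ (z\notin I)\big\}.$$
Each of these is bounded and contains $0$. By Balas's theorem [Ba], the convex hull of a union of nonempty polytopes has an explicit extended formulation of size linear in the total size of their formulations. By induction, $C_D$ has one of size $2^{O(mD)}\mathrm{poly}(d)$. So linear programming performs each test within the time bound.

*Computing the family.* At each node, store one set for each canonical sketch that occurs. At a leaf, use the subset-sum dynamic program on masses. At an internal node, merge all pairs of stored sets from the two children whose total mass is within the limit. There are at most $(2qnd+1)|G|^m$ sketches per node. Output the sets stored at the root. ∎

## 4. A short list of blocks

Let $V_k(R,t)$ be the best expected credit with $k$ rounds left, available items $R$ and load $t$. Then $V_0=0$, and $V_k(R,t)$ is the largest of the values
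$$r_j(t)+\mathbb EV_{k-1}(R\setminus\{j\},t+S_j)\qquad(j\in R),$$
$$Q_k(R,t,X):=\mathbb E\big[r_X(t+S_X)+V_{k-1}(R\setminus X,t+S_X)\big]\qquad(X\subseteq R).$$
By backward induction, neither randomization nor knowledge of the individual past sizes increases these values. The function $V_k$ is nonincreasing in $t$ and nondecreasing in $k$ and $R$.

Put $U=V_D([n],0)$, and assume $U>0$. Then $V_k(R,t)\le U$ for $k\le D$, and $r_j(t)\le U$.

**Lemma 9.** For all $X$, $t$ and $u$,
$$\Pr[t+S_X\le u]\le2^{-\lfloor r_X(u)/(3U)\rfloor},\qquad \mathbb E\big[r_X(t+S_X)^2\big]\le64U^2 .$$

*Proof.* Greedily form $\lfloor r_X(u)/(3U)\rfloor$ disjoint groups $Y\subseteq X$ with $2U\le r_Y(u)<3U$. Each group satisfies
$$U\ge\mathbb E\,r_Y(t+S_Y)\ge2U\Pr[t+S_Y\le u].$$
Independence of the groups gives the first bound. It implies $\Pr[r_X(t+S_X)\ge3iU]\le2^{-i}$ for all integers $i\ge0$. So the second moment is at most $9U^2\sum_{i\ge0}(2i+1)2^{-i}=54U^2$. ∎

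**Proposition 10.** Given $R$, $D$ and $\gamma\in(0,1/15]$, one can compute in time $N^{\mathrm{poly}(D/\gamma)}$ a list $\mathcal K(R)$ of subsets of $R$ with two properties.

(i) For every $X\subseteq R$ and every integer $u_0\ge0$, some $X'\in\mathcal K(R)$ satisfies
$$r_{X'}(u)\ge r_X(u)-O(\gamma)\,r_X(u_0)\ \text{ for all }u\ge u_0,\qquad \Pr[S_{X'}>y]\le\Pr[S_X>y]+O(\gamma)\ \text{ for all }y.$$

(ii) For every $X\subseteq R$, $t\ge0$ and $1\le k\le D$, some $X'\in\mathcal K(R)$ satisfies
$$Q_k(R,t,X')\ge Q_k(R,t,X)-O(D\sqrt\gamma)\,U .$$

*Proof.* Set
$$\zeta=\frac\gamma D,\quad L=\lceil\zeta^{-3}\rceil,\quad\alpha=\frac\zeta L,\quad\beta=\zeta\alpha,\quad d=\Big\lceil\frac4\beta\Big\rceil+5,\quad\eta=\frac{\beta^2}{dD^2}.$$
Let $T$ consist of $0$, all possible item sizes, and all points at which some $r_j$ takes a new value. Then $|T|=O(N)$. Rounding an argument down to $T$ changes neither $r_j(u)$ nor $\Pr[S_j>y]$.

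Fix $X$ and $u_0$, where we may assume $u_0\in T$. We construct $X'$ from a small amount of information about $X$, which the algorithm enumerates.

**Step 1: vectors.** Let $\sigma$ be the least point of $T$ with $\sum_{j\in X}\Pr[S_j>\sigma]\le L$. Round $\sum_{j\in X}\mathbb E\min\{S_j,\sigma\}$ up to an integer power of two and call it $\mu$. Round $r_X(u_0)$ up in the same way and call it $M$. Zero is left unchanged.

If $\sigma>0$, its minimality gives $\sum_{j\in X}\Pr[S_j\ge\sigma]>L$. So in all cases
$$\mu\ge L\sigma.\tag{3}$$

With the conventions $0/0=0$ and $x/0=\infty$ for $x>0$, define
$$f_j(y)=\frac{\Pr[S_j>y]}L\ \ (y\ge\sigma),\qquad g_j(u)=\frac{r_j(u)}M\ \ (u\ge u_0),\qquad h_j=\frac{\mathbb E\min\{S_j,\sigma\}}\mu .$$
The sums $f_X$, $g_X$ and $h_X$ are at most $1$.

For each value that $\lfloor f_X/\beta\rfloor$ takes on $T\cap[\sigma,\infty)$, select the first and last points where it is taken. Call the selected set $\Theta_f$. It contains $\sigma$ and $\max T$, and has at most $2/\beta+2$ points. Two consecutive selected points are either adjacent in $T$ or have $f_X$-values within $\beta$. Define $\Theta_g$ in the same way from $g_X$ on $T\cap[u_0,\infty)$.

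Let $a_j$ list $h_j$, the values of $f_j$ on $\Theta_f$, and the values of $g_j$ on $\Theta_g$, padded with zeros to dimension $d$. Call $j\in R$ *light* if $\|a_j\|\le\eta$. Split $X$ into its light items $X_0$ and its other items $H$. Since $\|a_X\|\le1$, we have $|H|\le d/\eta$.

**Step 2: the list.** Apply Lemma 8 to the light items of $R$. Its family contains a set $X_1$ with $\operatorname{dist}(X_0,X_1)\le\beta$. Put $X^+=H\cup X_1$.

We now remove a set $Z$ of small reward to create room. If $\mu=0$, take $Z=\emptyset$. Otherwise $h_{X^+}\ge1/2-\beta\ge1/3$, and every $h_j\le1/L\le\gamma$ by (3). Greedily form $\lfloor1/(15\gamma)\rfloor$ disjoint groups in $X^+$, each with $h$-sum in $[4\gamma,5\gamma)$. Let $Z$ be the group with the least reward at $u_0$.

We have $r_{X^+}(u_0)\le2M$. When $\mu>0$, the sum $\sum_{j\in Z}\min\{S_j,\sigma\}$ has mean at least $4\gamma\mu$ and variance at most $5\gamma\mu\sigma\le5\gamma\mu^2/L$. By averaging and Chebyshev's inequality,
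$$r_Z(u_0)=O(\gamma)M,\qquad\Pr[S_Z<3\gamma\mu]=O(\gamma).\tag{4}$$

Set $X'=X^+\setminus Z$. The algorithm tries every tuple $(\sigma,u_0,\mu,M,\Theta_f,\Theta_g,H)$ and every member $X_1$ of the resulting family, discarding choices for which the groups cannot be formed. There are polynomially many candidates for $\mu$ and $M$, so this takes time $N^{\mathrm{poly}(D/\gamma)}$. The resulting sets $X'$ form $\mathcal K(R)$.

**Step 3: similar vectors give similar blocks.**

*Claim.* Let each of $Y,Y'$ be a subset of $X_0$ or of $X_1$, and suppose $\|a_Y-a_{Y'}\|\le\alpha$. Then $|r_Y(u)-r_{Y'}(u)|\le4\alpha M$ for all $u\ge u_0$. Moreover, a size vector for $Y$ and a size vector for $Y'$ can be coupled so that
$$\Pr[S_{Y'}>S_Y+3\zeta\mu]=O(\zeta).$$
An item in both sets need not receive the same size in both vectors.

*Proof of the claim.* On $\Theta_f$, the functions $f_Y$ and $f_{Y'}$ differ by at most $\alpha$. Between consecutive selected points that are not adjacent in $T$, the function $f_{X_0}$ falls by at most $\beta$. Hence $f_{X_1}$ falls by at most $3\beta$, and so does $f_Y$. By monotonicity,
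$$|f_Y(y)-f_{Y'}(y)|\le\alpha+3\beta\le4\alpha\qquad(y\ge\sigma).\tag{5}$$
The same argument for $g$ proves the reward bound.

For the coupling, write $S_j=\min\{S_j,\sigma\}+(S_j-\sigma)^+$. For each of $Y$ and $Y'$, the sum of the first parts has variance at most $2\mu\sigma\le2\zeta^3\mu^2$. The two means differ by at most $\alpha\mu\le\zeta\mu$. So under any coupling these two sums differ by at most $3\zeta\mu$, except with probability $4\zeta$.

For the second parts we use Le Cam's theorem [LC]. It says that a sum of independent variables, nonzero with probabilities $p_j$, is within total variation distance $\sum p_j^2$ of the compound Poisson variable whose jump measure is the sum of their laws away from zero. Here $p_j\le L\eta$ and $\sum p_j\le2L$, so the distance is at most $2L^2\eta\le2\zeta$.

The compound Poisson variable for $Y$ can be written as $\sum_{z\in\Gamma}q_Y(z)$, where $\Gamma$ is a unit-rate Poisson process on $(0,\infty)$ and
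$$q_Y(z)=\min\{x\ge0:\ Lf_Y(\sigma+x)\le z\}.$$
By (5), $q_{Y'}(z+4\zeta)\le q_Y(z)$. Use $\Gamma$ for $Y'$, and the positive points of $\Gamma-4\zeta$ for $Y$. Unless $\Gamma$ meets $(0,4\zeta]$, the sum for $Y'$ is at most the sum for $Y$.

This couples the sums of the second parts with failure probability $O(\zeta)$. Extend the coupling by drawing each full size vector conditionally on that sum. The claim follows.

Apply the claim to $Y=X_0$ and $Y'=X_1$, and use common, independent sizes on $H$. With (4), we get
$$r_{X'}(u)\ge r_X(u)-O(\gamma)M\quad(u\ge u_0),\qquad \Pr\big[S_{X'}>S_X-3\gamma\mu+3\zeta\mu\big]=O(\gamma).\tag{6}$$
Since $\zeta\le\gamma$ and $M\le2r_X(u_0)$, this proves (i).

**Step 4: the later rounds.** For (ii), take the least $u$ with $\Pr[t+S_X\le u]\ge\gamma$, and round it down to $T$ to get $u_0$. Then $\Pr[t+S_X<u_0]<\gamma$. By Lemma 9, $M=O(U\log(1/\gamma))$. Construct $X'$ as above.

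Let the *virtual* policy insert $X$ and then play optimally and deterministically for $k-1$ rounds. Its moves after the first round form a forest, indexed by its observations. Put $F=X_1\setminus X_0$. At a node $v$ that inserts a block $X_v$, let $Y_v=X_v\cap F$. At a node that inserts a single item, let $Y_v=\emptyset$.

Lemma 6 gives sets $Y'_v\subseteq X_0\setminus X_1$ with expected total error at most $\beta+D\sqrt{d\eta}=2\beta$. Call $v$ *bad* if $\|a_{Y_v}-a_{Y'_v}\|>\alpha$. The path meets a bad node with probability at most $2\beta/\alpha=2\zeta$.

The following *real* policy is used only in the analysis.

- In the first round it inserts $X'$ and samples sizes for $Z$. This gives a size vector for $X^+$. It then draws virtual sizes for $X$ from the coupling behind (6).
- At a block node $v$ it inserts $(X_v\setminus F)\cup Y'_v$. Items of $X_v\setminus F$ keep their real sizes as virtual sizes. Virtual sizes for $Y_v$ are drawn from the claim's coupling, given the real sizes of $Y'_v$. If $v$ is bad, they are drawn independently.
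- At a node with a single item $j\notin F$, it inserts $j$ and uses its real size as the virtual size. If $j\in F$, it inserts nothing and samples a virtual size.

No item is inserted twice. Indeed, the virtual policy's later items outside $F$ avoid $X\cup X^+$, while the sets $Y'_v$ lie in $X\setminus X^+$ and are disjoint along paths. In every round the virtual sizes have the correct law given the past. So the virtual credit $W$ has mean $Q_k(R,t,X)$, while the real credit has mean at most $Q_k(R,t,X')$.

Let $\mathcal E$ be the event that the virtual load after the first round is at least $u_0$, no bad node is met, and all the size comparisons from (6) and the claim succeed. Its complement has probability $O(\gamma+D\zeta)=O(\gamma)$.

On $\mathcal E$, after round $i\le D$,
$$\text{real load}\ \le\ \text{virtual load}-3\gamma\mu+3i\zeta\mu\ \le\ \text{virtual load}.$$
Compared with the virtual policy, the real policy therefore loses at most $O(\gamma)M$ in the first round, $4\alpha M$ at each later block, and $\eta M$ at each skipped single item. Its total loss on $\mathcal E$ is $O(\gamma)M=O(\sqrt\gamma)U$.

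By Lemma 9 and Minkowski's inequality, $(\mathbb EW^2)^{1/2}\le8DU$. By Cauchy–Schwarz, the complement of $\mathcal E$ contributes $O(D\sqrt\gamma)U$ to $\mathbb EW$. This proves (ii). ∎

## 5. The algorithm

**Proof of Theorem 3.** First, the distribution function of any $S_X$ can be approximated uniformly within $\gamma/(n+1)$ in time $\mathrm{poly}(N/\gamma)$. Convolve one item at a time, and after each step replace the current law by $\lceil n(n+1)/\gamma\rceil$ equally likely quantiles. Convolution does not increase the uniform distance between distribution functions, so the errors add.

The function $x\mapsto r_X(t+x)+V_{k-1}(R\setminus X,t+x)$ is monotone, with values in $[0,(n+1)U]$. So using the approximate law changes $Q_k(R,t,X)$ by at most $\gamma U$.

Compute $\hat V_k(R,t)$ by the recursion for $V_k$, with two changes: try only blocks in $\mathcal K(R)$, and use their approximate size laws. All single items are still tried. The recursion has depth $D$ and branching $N^{\mathrm{poly}(D/\gamma)}$, so it takes time $N^{\mathrm{poly}(D/\gamma)}$.

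By Proposition 10(ii) and induction, there is $e_0=O(D\sqrt\gamma)U$ such that $|\hat V_k-V_k|\le ke_0$ at every state. Likewise, the estimated value of each tried move is within $ke_0$ of its true value.

In each round, the policy runs this computation from its actual state and takes the move with the best estimate. That move has true value at least $V_k-2ke_0$. Summing over rounds, the expected credit is at least $U-D(D+1)e_0$. Take $\gamma$ to be a sufficiently small constant times $\varepsilon^2/D^6$. ∎

**Proof of Theorem 1.** For (a), take $s=s_0$ and $\Delta=0$.

For (b), take $\Delta=\lfloor\delta B\rfloor$. If $\Delta\ge1$, take $s=\Delta$, so that $B/s\le2/\delta$. If $\Delta=0$, take $s=1$, so that $B/s<1/\delta$.

In every case, apply Theorem 2 with accuracy $\varepsilon/2$. Then apply Theorem 3 to the rewards $r^\Delta$ with accuracy $\varepsilon/2$. True rewards are at least credits, which gives the guarantee. In case (a) we have $(1-\varepsilon/2)\mathrm{OPT}\le U\le\mathrm{OPT}$, so $\hat V_D([n],0)$ also estimates OPT. ∎

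**Proof of Corollary 5.** Use $r_j(t)=v_j\mathbf 1\{t\le B\}$ and $D=1$. Apply Proposition 10(i) to an optimal set, with $u=u_0=0$. For an absolute constant $C$, the list contains a set with at least $1-C\gamma$ times the optimal value and overflow probability at most $p+C\gamma$.

Estimate the overflow probability of each listed set within $\gamma$, as above. Return the most valuable set whose estimate is at most $p+(C+1)\gamma$. Taking $\gamma=\min\{1/15,\ \varepsilon/(C+2)\}$ finishes the proof. ∎

## 6. The lower bound: proof of Theorem 4

Fix integers $c\ge1$ and $m\ge2$, and let $B=2^{cm+1}$. There are *ordinary* items $j=1,\dots,cm$, each of value $1/m$, with
$$S_j=\begin{cases}2^j&\text{with probability }1-1/m,\\ B-2^j+2&\text{with probability }1/m\quad(\text{the item is then }\textit{long}).\end{cases}$$
There is also one *special* item of value $m$. Its size is $0$ with probability $1/m$, and $B+1$ otherwise.

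An adaptive policy inserts $1,2,\dots$ until an item is long or none remain, and then inserts the special item. A long item fills the knapsack exactly, because $\sum_{i<j}2^i=2^j-2$. So every inserted ordinary item fits, and
$$\mathrm{OPT}\ge\big(1-(1-1/m)^{cm}\big)+1\ge2-e^{-c}.$$

Now consider a $D$-batch policy, which we may take to be deterministic. Insertions end at the first overflow. We split its reward at the first long item.

*Reward up to and including the first long item.* The value of an ordinary item equals its probability of being long. So ordinary items contribute at most the probability that some long item is inserted. The special item contributes at most the probability that it is inserted before any long item. Both events can occur only if the special item has size $0$. So this part of the reward is at most $1+1/m$.

*Reward after the first long item.* Suppose the first long item is $j$. Any ordinary item $i>j$ has size at least $2^i$, so it cannot fit together with $j$. Hence a later item $x$ can be inserted only if $j$ has the largest index among the ordinary items of its batch that precede $x$.

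Fix $x$ and a batch. Given the history before that batch, this condition identifies at most one item $j$, which is long with probability $1/m$. So $x$ is inserted after a long item with probability at most $D/m$, and this event is independent of the size of $x$. Since $\sum_xv_x\Pr[S_x\le B]=c+1$, this part of the reward is at most $(c+1)D/m$.

The total expected reward is therefore at most $1+(c+2)D/m$. Given $\varepsilon\le1/2$, choose $c$ with $e^{-c}\le\varepsilon$. For $D\le\varepsilon m/(c+2)$, the ratio to OPT is at most
$$\frac{1+\varepsilon}{2-\varepsilon}\le\frac12+\varepsilon .$$
Since $\log_2B=cm+1$, this proves the lower bound on rounds. Nonadaptive policies are the case $D=1$, so the adaptivity gap is at least $2$. ∎

## References

- [Ba] E. Balas. Disjunctive programming: properties of the convex hull of feasible points. *Discrete Applied Mathematics* 89, 1998.
- [BGK] A. Bhalgat, A. Goel, S. Khanna. Improved approximation results for stochastic knapsack problems. SODA 2011.
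- [Bh] A. Bhalgat. A $(2+\varepsilon)$-approximation algorithm for the stochastic knapsack problem. Manuscript, 2011.
- [BS] J. Bentley, J. Saxe. Decomposable searching problems I: static-to-dynamic transformation. *Journal of Algorithms* 1, 1980.
- [BT] Z. Barak, I. Talgam-Cohen. Stochastic knapsack: semi-adaptivity gaps and improved approximation. arXiv:2602.24042, 2026.
- [De] A. De. Boolean function analysis meets stochastic optimization: an approximation scheme for stochastic knapsack. SODA 2018. arXiv:1712.00918.
- [DGV] B. Dean, M. Goemans, J. Vondrák. Approximating the stochastic knapsack problem: the benefit of adaptivity. *Mathematics of Operations Research* 33, 2008.
- [DKW] A. De, S. Khanna, N. White. Stochastic knapsack without relaxing the capacity. FOCS 2025.
- [FSZ] Y. Faenza, D. Segev, L. Zhang. Approximation algorithms for the generalized incremental knapsack problem. arXiv:2009.07248.
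- [GKMR] A. Gupta, R. Krishnaswamy, M. Molinaro, R. Ravi. Approximation algorithms for correlated knapsacks and non-martingale bandits. FOCS 2011. arXiv:1102.3749.
- [KRT] J. Kleinberg, Y. Rabani, É. Tardos. Allocating bandwidth for bursty connections. STOC 1997.
- [LC] L. Le Cam. An approximation theorem for the Poisson binomial distribution. *Pacific Journal of Mathematics* 10, 1960.
- [LY] J. Li, W. Yuan. Stochastic combinatorial optimization via Poisson approximation. STOC 2013. arXiv:1211.1149.
- [Ma] W. Ma. Improvements and generalizations of stochastic knapsack and Markovian bandits approximation algorithms. *Mathematics of Operations Research* 43, 2018. arXiv:1306.1149.
- [SB] S. Shalev-Shwartz, S. Ben-David. *Understanding Machine Learning.* Cambridge University Press, 2014.
- [YK] T. Yoshinaga, Y. Kawase. Size-stochastic knapsack online contention resolution schemes. arXiv preprint, 2023.
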